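\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\p}{\partial}
\newcommand{\ri}{r_{\rm i}}
\newcommand{\jap}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Asymptotic completeness up to extremality]{Asymptotic completeness
for the Klein-Gordon equation on De Sitter Kerr black holes, up to and
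including the extremal case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a Klein-Gordon field of mass $m$ outside a rotating De Sitter
Kerr black hole, which may be extremal. We prove asymptotic completeness in
the charge space $H^{1/2}\oplus H^{-1/2}$, with bounds that are uniform in
the angular momentum of the field and as the surface gravity $\kappa$ tends
to zero. On the energy space the norm of the evolution has exact order
$\min(\jap t,\kappa^{-1})^{1/2}$, and asymptotic completeness holds there
if and only if the black hole is not extremal. The results cover all non
zero angular momenta if $m^2\le5\Lambda/3$, and all but finitely many for
any mass.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Introduction}
A scattering theory is \emph{asymptotically complete} if every solution is
determined by, and can be rebuilt from, a simple large time profile. For a
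scalar field outside a rotating black hole the main obstacle is
\emph{superradiance}: none of the conserved energies is positive, and even
the boundedness of the evolution is in doubt. Georgescu, G\'erard and
H\"afner \cite[Thm.~1.1]{GGH} proved asymptotic completeness in the energy
space on the De Sitter Kerr metric, for a small angular momentum $a$ of the
black hole and a fixed angular momentum $n$ of the field. Earlier results
dealt with non superradiant modes, see H\"afner \cite{Ha}, or with one
space dimension, see Bachelot \cite{Ba}. Later Besset \cite{Be} treated
charged fields on the De Sitter Reissner-Nordstr\"om metric, and Dafermos,
Rodnianski and Shlapentokh-Rothman \cite{DRS2} treated the wave equation on
all subextremal Kerr metrics.

Much is now known on the related question of decay. After the works of
Dyatlov \cite{Dy} and Vasy \cite{Va}, Petersen and Vasy \cite{PV} obtained
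resonance expansions on all subextremal De Sitter Kerr metrics.
Mavrogiannis \cite{Ma} proved boundedness and Morawetz estimates on slices
crossing the horizons, assuming mode stability. Following a partial result
of Casals and Teixeira da Costa \cite{CT}, Hintz \cite{Hi} proved mode
stability in the subextremal range for $m^2\le\sqrt2\,\Lambda$. These decay
results use the redshift and do not cover extremal black holes. On extremal
Kerr, Teixeira da Costa \cite{TC} proved mode stability away from the
thresholds, and Gajic \cite{Ga1} found instabilities of non axisymmetric
waves. The singular behavior at the superradiant threshold goes back to
Starobinsky \cite{St}. For extremal Reissner-Nordstr\"om metrics we refer
to the scattering theory of \cite{AAG} and to the estimates for charged
fields in \cite{Ga2}.

In this paper we remove the restriction on $a$ altogether, and we obtain
bounds that are uniform in $n$. The theorem of \cite{GGH} turns out to
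extend exactly to the subextremal range, and we find the optimal rate at
which the energy bound degenerates. The statement that holds in the whole
range has half a derivative less. It is set in the \emph{charge space} (the
name is from \cite{GGH1}), whose norm counts particles instead of measuring
their energy. We know of no earlier boundedness or scattering theorem for
non axisymmetric scalar fields on an extremal De Sitter Kerr black hole.

\subsection{The Klein-Gordon equation on the De Sitter Kerr metric}
By scaling we take $\Lambda=3$. The metric is
\begin{gather*}
g=\frac{\Delta(dt-a\sin^2\theta\,d\varphi)^2
-\Delta_\theta\sin^2\theta\,((r^2+a^2)d\varphi-a\,dt)^2}{\Xi^2\rho^2}
-\rho^2\Big(\frac{dr^2}{\Delta}+\frac{d\theta^2}{\Delta_\theta}\Big),\\
\Delta=(r^2+a^2)(1-r^2)-2Mr,\quad \Delta_\theta=1+a^2\cos^2\theta,\quad
\rho^2=r^2+a^2\cos^2\theta,\quad\Xi=1+a^2.
\end{gather*}
We assume that
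\begin{equation}\label{param}
a\ne0\quad\text{and $\Delta$ has three positive roots }\ri\le r_-<r_+,
\end{equation}
and we work in $r_-<r<r_+$. The number $\kappa:=r_--\ri$ is comparable to
the surface gravity of the event horizon. The black hole is \emph{extremal}
if $\kappa=0$. Put $\Omega(r)=a/(r^2+a^2)$, $\Omega_\pm=\Omega(r_\pm)$ and
$\omega_\pm=n\Omega_\pm$. We define functions $x,T,\Psi$ of $r$, vanishing
at $(r_-+r_+)/2$, by
\[
dx=\Delta^{-1}dr,\qquad dT=\Xi(r^2+a^2)\,dx,\qquad d\Psi=\Xi a\,dx .
\]
For $u$ proportional to $e^{in\varphi}$ the equation $(\Box_g+m^2)u=0$
reads $P(i\p_t)u=0$, where
\begin{gather*}
P(\omega)=-\p_x^2-K^2+\Delta(\cA(\omega)+m^2r^2),\qquad
K=\Xi((r^2+a^2)\omega-an),\\
\cA(\omega)=-\frac1{\sin\theta}\p_\theta\Delta_\theta\sin\theta\,\p_\theta
+\frac{\Xi^2(n-a\omega\sin^2\theta)^2}{\Delta_\theta\sin^2\theta}
+m^2a^2\cos^2\theta .
\end{gather*}
Completing the square in $\omega$ gives
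$P(\omega)=\beta(h_0-(\omega-k)^2)$, with
\begin{gather*}
\beta=\Xi^2\big((r^2+a^2)^2-a^2\Delta\sin^2\theta/\Delta_\theta\big),\qquad
\beta k=\Xi^2an\big(r^2+a^2-\Delta/\Delta_\theta\big),\\
\beta h_0=-\p_x^2+\Delta\Big(-\frac1{\sin\theta}\p_\theta\Delta_\theta
\sin\theta\,\p_\theta+\frac{\Xi^4\rho^4n^2}{\beta\Delta_\theta\sin^2\theta}
+m^2\rho^2\Big).
\end{gather*}
Let $\cH$ be the subspace of $L^2(\R\times S^2,\beta\,dx\,dS)$ of angular
momentum $n$, with scalar product $(\cdot|\cdot)$ and norm $\|\cdot\|$.
The operator $h_0$ is selfadjoint and positive on $\cH$. The Cauchy data
$f=(f_0,f_1)=(u,(i\p_t-k)u)$ satisfy
\[
i\p_tf=Hf,\qquad H=\begin{pmatrix}k&1\\h_0&k\end{pmatrix}.
\]
For $0\le s\le1$ let $\cE^s$ be the homogeneous space with the norm
\[
\|f\|_s^2=\|h_0^{s/2}f_0\|^2+\|h_0^{(s-1)/2}f_1\|^2 .
\]
The \emph{energy space} $\cE^1$ is unitarily equivalent to the space
$\dot\cE^n$ of \cite{GGH}. We call $\cE^{1/2}$ the \emph{charge space}. The
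conserved \emph{charge} $q(f,g)=(f_0|g_1)+(f_1|g_0)$ identifies $\cE^{1-s}$
with the adjoint space of $\cE^s$.

\subsection{Results}
A \emph{profile} is a pair $F=(F_-,F_+)$ of functions on $\R_t\times S^2$
of angular momentum $n$. Let $\cP^s$ be the homogeneous space of profiles
with the norm
\[
|F|_s^2=2\sum_\pm\Xi(r_\pm^2+a^2)\,
\big\||\p_t+\Omega_\pm\p_\varphi|^sF_\pm\big\|^2_{L^2(\R\times S^2)} .
\]
Let $i_\pm(x)$ be smooth cutoffs, equal to $1$ near $\pm\infty$ and to $0$
near $\mp\infty$. The comparison dynamics is transport along the principal
null geodesics. We denote by $f^F(t)$ the Cauchy data at time $t$ of
\[
\sum_\pm i_\pm F_\pm(t\pm T,\theta,\varphi\pm\Psi).
\]
If $\kappa>0$, then $\Psi-\Omega_\pm T$ has a limit at $r_\pm$, and these
are the asymptotic profiles of \cite{GGH} up to a fixed rotation. If
$\kappa=0$, then $\Psi-\Omega_-T$ is a logarithmic long range correction.

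\begin{definition}
An integer $n\ne0$ is \emph{admissible} if
$m^2\le\frac{\Lambda}{12}(n^2+3|n|+16)$. The value $n=0$ is admissible if
$m>0$.
\end{definition}

Thus every $n\neq0$ is admissible if $m^2\le\frac53\Lambda$. This range
includes the massless and the conformally coupled equations.

\begin{theorem}\label{main}
Fix $m\ge0$ and a compact set of parameters $(M,a)$ satisfying
\eqref{param}, which may contain extremal ones. There is $C>0$ such that
the following holds for all these parameters and all admissible $n$. For
$F$ in a subspace $\cD$ which is dense in $\cP^{1/2}$ and in $\cP^1$, the
limit
\begin{equation}\label{wave}
WF=\lim_{t\to-\infty}e^{itH}f^F(t)
\end{equation}
exists in $\cE^{1/2}$ and in $\cE^1$. Moreover:
\begin{enumerate}
\item $\|e^{-itH}\|_{\mathcal B(\cE^{1/2})}\le C$ for all $t\in\R$, and $W$
extends to an isomorphism of $\cP^{1/2}$ onto $\cE^{1/2}$ with
$\|W\|,\|W^{-1}\|\le C$.
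\item For all $t\in\R$,
\[
C^{-1}\min(\jap t,\kappa^{-1})^{1/2}\le
\sup_{n\ \rm admissible}\|e^{-itH}\|_{\mathcal B(\cE^1)}
\le C\min(\jap t,\kappa^{-1})^{1/2}.
\]
\item If $\kappa>0$, then $W$ extends to an isomorphism of $\cP^1$ onto
$\cE^1$ with $\|W\|,\|W^{-1}\|\le C\kappa^{-1/2}$. The direct and inverse
wave operators of \cite[Thm.~1.1]{GGH} exist and are bounded uniformly in
$n$.
\item If $\kappa=0$ and $|n|$ is large, then $W$ is unbounded from $\cP^1$
to $\cE^1$, and there are $f\in\cE^1$ with
$\sup_t\|e^{-itH}f\|_1=\infty$.
\end{enumerate}
\end{theorem}

Since $C$ is independent of $n$, the theorem holds on the direct sum over
all admissible $n$. The statements for $t\to+\infty$ follow from the
isometry $(t,\varphi)\mapsto(-t,-\varphi)$.

\begin{remark}
We claim nothing for the finitely many $n\ne0$ that are not admissible when
$m^2>\frac53\Lambda$. For small $a$ they are covered by \cite{GGH}. In
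general some restriction on $m$ is expected to be necessary, see
\cite{Hi,Ma}, but our condition is not meant to be sharp. As in \cite{GGH}
we leave out the selfadjoint case $n=m=0$, where the homogeneous spaces are
not spaces of distributions.
\end{remark}

\subsection{Plan of the paper}
\begin{itemize}
\item[--] In Sect.~\ref{secBG} we cut the exterior into regions, each with
a timelike Killing field. There are about $|\log\kappa|$ of them, and
infinitely many if $\kappa=0$. The use of such local Killing fields
together with a frequency decomposition goes back to \cite{DRS1}.
\item[--] In Sect.~\ref{secODE} we study the radial equation. The currents
are of the form introduced by Hintz \cite{Hi}, who also had the idea of
using a Hardy type inequality for the mass term. We give weights whose
signs can be checked by hand and which still work at $\kappa=0$. They yield
an explicit bound on the superradiant gain and local bounds for the
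generalized eigenfunctions.
\item[--] In Sect.~\ref{secB1} we bound the wave operator in the charge
space. We use an evolution in imaginary time, and no estimate at the
trapped set is needed.
\item[--] Completeness in the charge space is shown in Sect.~\ref{secAC1}.
We rely on \cite{PV,Hi} to exclude growing solutions for $\kappa>0$. As in
\cite{Ga2}, the extremal case is reached through uniform estimates.
\item[--] In Sects.~\ref{secB2} and \ref{secAC2} we prove the statements on
the energy space.
\end{itemize}

\section{Background on the Klein-Gordon operator}\label{secBG}
\subsection{Notations}
The constants in $\lesssim$ and $\simeq$ depend only on $m$ and on the
compact parameter set, unless we say otherwise. The letter $p$ denotes an
absolute exponent which may change from line to line. A prime on a function
of $r$ means $\p_r$. We put $z=r-r_-$. By the symmetry
$\varphi\mapsto-\varphi$ and complex conjugation we may assume that $a>0$
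and $n\ge0$. \emph{Unless $n=0$ is mentioned, $n\ge1$ is admissible.}

We have $\Delta=\Delta_1\Delta_2$, where
\[
\Delta_1=(r-\ri)(r-r_-)=z(z+\kappa),\qquad
\Delta_2=(r_+-r)(r+\ri+r_-+r_+).
\]
Note that $-\Delta_2'=2r+\ri+r_-$. Comparing coefficients gives
$a^2=\ri r_-\Delta_2(0)$ and $1-a^2=\Delta_2(0)+\ri^2+\ri r_-+r_-^2$. Hence
\begin{equation}\label{elem}
r_+<1,\qquad a<r_-,\qquad a\Omega_-<1/2,\qquad
\Delta\le r^2\ \text{ on }[r_-,r_+].
\end{equation}
It follows that $\beta\simeq1$ and that
$|k-n\Omega(r)|+|\p_xk|+|\p_\theta k|\lesssim n\Delta$.

\subsection{Spaces and dynamics}
We have $(h_0u|u)\simeq\int(|u_x|^2+\Delta|\nabla_{S^2}u|^2)\,dx\,dS$.
Hardy's inequality and the operator monotonicity of the square root give
\begin{equation}\label{hardy}
n^2\Delta+\jap x^{-2}\lesssim h_0,\qquad n\sqrt\Delta\lesssim h_0^{1/2}.
\end{equation}
So each $\cE^s$ is a space of distributions in which $C_0^\infty$ is dense.
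Multiplication by a bounded function $\chi$ with
$|\p_x\chi|\lesssim\jap x^{-1}+\sqrt\Delta$ and $|\p_\theta\chi|\lesssim1$
is bounded on $\cH$ and on $h_0^{-1/2}\cH$. By duality and interpolation it
is bounded on each $\cE^s$. In particular
$\|k\|_{\mathcal B(\cE^s)}\lesssim n$. Thus $H$ is a bounded perturbation
of a selfadjoint operator on $\cE^s$, and it generates a group preserving
$q$. The propagation speed in $x$ is $O(1)$, and a smooth solution $f(t)$
satisfies
\begin{equation}\label{gron}
\Big|\frac d{dt}\|f\|_1^2\Big|=|(f_0|[h_0,k]f_0)|
\lesssim\Big(\sup_{\supp f}\sqrt\Delta\Big)\|f\|_1^2 .
\end{equation}
For $n=0$ and $m>0$, Hardy's inequality still holds and $H$ is selfadjoint
and injective on each $\cE^s$.

\subsection{Local Killing fields}
Let $\delta>0$ be small. Put $z_j=(1-\delta)^j(r_+-r_-)$ and $r_j=r_-+z_j$.
Let $N$ be the first index with $z_N\le\delta\kappa$, and $N=\infty$ if
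$\kappa=0$. Define
\[
\ell_j=n\Omega(r_j)\quad(0\le j<N),\qquad\ell_N=\omega_- .
\]
These numbers increase from $\ell_0=\omega_+$. For $1\le j\le N$ let
\[
J_j=\{r_{j+1}\le r\le r_j\},\qquad B_j=[\ell_{j-1},\ell_j],
\]
and let $\tilde J_j,\tilde B_j$ be the concentric intervals (in $r$, resp.\
$\omega$) of twice the length. Sets whose index is out of range are
omitted. Choose a smooth partition of unity $\sum_{j=0}^N\chi_j(r)^2=1$
such that $\Theta_j:=\sum_{i<j}\chi_i^2$ equals $1$ for $r\ge r_j$ and $0$
for $r\le r_{j+1}$. Then $\p_x\chi_j$ is supported in
$U_j:=J_j\cup J_{j+1}$. Put
$\cO_j=\supp\chi_j\cup\tilde J_j\cup\tilde J_{j+1}$.

We claim that, with $C$ independent of $\delta$,
\begin{equation}\label{barrier}
0<a\omega\le n/2,\quad K^2\le C\delta n^2\Delta\qquad
\text{if }\omega=\ell_j,\ r\in\cO_j,\quad
\text{or if }\omega\in\tilde B_j,\ r\in\tilde J_j .
\end{equation}
Indeed, for $0<j<N$ we have $|K|\le Cn\delta z_j$ and
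$\Delta\ge c\delta z_j^2$. For $j=0$ we have $|K|\le Cn(r_+-r)$ with
$r_+-r\le C\delta$. For $j=N$ we have $|K|\le Cnz$ and
$\Delta\ge c\kappa z$ with $z\le2\delta\kappa$.

We now fix $\delta$ so small that $C\delta\le1/8$ (one more smallness
condition is used in Lemma~\ref{ends}), and we let all constants depend on
it. On $\tilde J_j$ we have $\Delta\simeq z_j^2$, and the $x$-length of
$J_j$ is $\simeq z_j^{-1}$. We can arrange that
$|\p_x^i\chi_j|\lesssim z_j^i$ for $i=1,2$. Also $|B_j|\simeq nz_j$, and
for some $c_0>0$ the interval
\[
Z_j=\{\omega:|\omega-\ell_j|\le c_0nz_j\}
\]
lies in $\tilde B_j$ and in $\tilde B_{j+1}$. The $Z_j$ have bounded
overlap.

\begin{lemma}\label{local}
\begin{enumerate}
\item[i)] $\sum_j\|\chi_jf\|_s^2\simeq\|f\|_s^2$ for $0\le s\le1$.
\item[ii)] If $f$ is supported in $\cO_j$, then
$q(f,(H-\ell_j)f)\simeq\|f\|_1^2$ and $\|(H-\ell_j)f\|_0\lesssim\|f\|_1$.
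\item[iii)] $[H,\chi_j]f=(0,[h_0,\chi_j]f_0)$, and
\[
\|[H,\chi_j]f\|_0\lesssim z_j\|f_0\|_{L^2(U_j)},\qquad
\Re q(\chi_jf,[H,\chi_j]f)=\int|\p_x\chi_j|^2|f_0|^2\,dx\,dS .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\sum_j|\p_x\chi_j|^2\lesssim\Delta$. So the maps
$u\mapsto(\chi_ju)_j$ and $(u_j)_j\mapsto\sum\chi_ju_j$ are bounded for the
norms of $\cH$ and $h_0^{-1/2}\cH$. Duality and interpolation give i). Next,
\[
q(f,(H-\ell_j)f)=\|f_1+(k-\ell_j)f_0\|^2
+\int\bar f_0\,P(\ell_j)f_0\,dx\,dS .
\]
By \eqref{barrier} the term $K^2$ in $P(\ell_j)$ is at most half of the
angular potential, so the last integral is $\simeq(h_0f_0|f_0)$. Moreover
$|k-\ell_j|\lesssim n\sqrt\Delta$ on $\cO_j$. With \eqref{hardy} this gives
ii). Part iii) follows from
$\beta[h_0,\chi]=-2\chi_x\p_x-\chi_{xx}$ by an integration by parts.
\end{proof}

\section{Estimates for the radial equation}\label{secODE}
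\subsection{Separation of variables}
For real $\omega$ the operator $\cA(\omega)$ has simple eigenvalues
$L_\nu(\omega)\ge0$ and orthonormal eigenfunctions $S_\nu(\omega)$ of
angular momentum $n$, which depend smoothly on $\omega$. If
$a\omega\le n/2$, its potential is at least
$n^2(1-\frac12\sin^2\theta)^2/\sin^2\theta\ge
\frac14n^2+\frac34n^2\cot^2\theta$. Expanding
$\int|v_\theta-\mu v\cot\theta|^2\sin\theta\,d\theta\ge0$ with
$\mu=\frac{\sqrt3}2n$, and using that $n$ is admissible, we find for every
eigenvalue $L$
\begin{equation}\label{Lbound}
L\ge\tfrac14n^2+\tfrac{\sqrt3}2n\ge\max\big(n,\tfrac{11}{10},m^2-4\big)
\qquad\text{if }a\omega\le n/2 .
\end{equation}
The function $e^{-i\omega t}R(r)S_\nu(\omega)$ solves the Klein-Gordon
equation if
\begin{equation}\label{ode}
R_{xx}+(K^2-\Delta V)R=0,\qquad V=L+m^2r^2,\quad L=L_\nu(\omega).
\end{equation}
Put $K_\pm=K(r_\pm)=\Xi(r_\pm^2+a^2)(\omega-\omega_\pm)$ and
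$\varsigma_\pm=\sgn K_\pm$. For $\omega\ne\omega_\pm$ there are outgoing
\emph{Jost solutions}
\begin{equation}\label{jost}
e_\pm=|K_\pm|^{-1/2}e^{\pm i(\omega T-n\Psi)}b_\pm(\omega,r),\qquad
b_\pm(\omega,r_\pm)=1,
\end{equation}
with $b_\pm$ smooth in $(\omega,r)$ up to $r=r_\pm$. The point $r_\pm$ is a
regular singular point, except that $r_-$ is irregular of rank one if
$\kappa=0$. In both cases this is classical, see \cite[Chs.~5, 7]{Ol}. Note
that $\p_x(\omega T-n\Psi)=K$. Any solution can be written as
$R=A_\pm\bar e_\pm+A_\pm^{\rm out}e_\pm$, and we call $A_\pm$ its
\emph{incoming amplitudes}. Since $\Im(\bar RR_x)$ is constant,
\begin{equation}\label{flux}
\sum_\pm\varsigma_\pm|A_\pm|^2=\sum_\pm\varsigma_\pm|A^{\rm out}_\pm|^2 .
\end{equation}

\subsection{Two monotone currents}
In this subsection $K=\alpha(r^2-r_*^2)$ with $\alpha>0$ and
$r_*\in[r_-,r_+]$, and $L$ is any number with
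$L\ge\max(\frac{11}{10},m^2-4)$. Let $R_{xx}+(K^2-\Delta V)R=G$. For real
functions $\phi,\eta$ of $r$ we put, as in \cite[Sect.~4]{Hi},
\[
X=R_x\mp iKR,\qquad
\cF_\pm=\frac{\phi K}{\Delta}|X|^2+\phi K'\Re(\bar RX)+(\eta-\phi KV)|R|^2.
\]
From $\Delta R'=X\pm iKR$ and
$\Delta X'=\Delta(V\mp iK')R\mp iKX+G$ we compute
\begin{align}
\cF_\pm'&=\cQ_\pm+\frac\phi\Delta
\Re\Big(\bar G\Big(\frac{2K}\Delta X+K'R\Big)\Big),\label{current}\\
\cQ_\pm&=\frac1K\Big(\frac{\phi K^2}\Delta\Big)'|X|^2
+\Big((\phi K')'+\frac{2\eta}\Delta\Big)\Re(\bar RX)
+\big(\eta'-K(\phi V)'\big)|R|^2.\nonumber
\end{align}
With $\gamma=\min(4,m^2)$, we choose
\[
\phi=\frac1r,\quad\eta=\gamma K(r-r_*)\quad\text{for }\cF_+,\qquad\qquad
\phi=r,\quad\eta=\frac{K\Delta}{2r}\quad\text{for }\cF_- .
\]

\begin{lemma}\label{mono}
We have $\cQ_+\ge0$ on $(r_*,r_+)$ and $\cQ_-\ge0$ on $(r_-,r_*)$. Moreover
\[
\cQ_+\gtrsim\frac{\kappa K}{\Delta\Delta_1}|X|^2\quad\text{if }r_*=r_-,
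\qquad\qquad
\cQ_-\gtrsim\frac\alpha\Delta|X|^2\quad\text{if }r_*=r_+ .
\]
\end{lemma}
\begin{proof}
In $\cQ_+$ the coefficient of $|X|^2$ is $K/(r\Delta)$ times
\[
\Big(\frac2{r-r_*}-\frac1{r-r_-}-\frac1{r-\ri}\Big)
+\Big(\frac2{r+r_*}-\frac1r\Big)+\frac{\Delta_1(2r+\ri+r_-)}{\Delta}.
\]
Both brackets are nonnegative, and the first equals $\kappa/\Delta_1$ if
$r_*=r_-$. The function $(r-y_1)(r-y_2)(2r+y_1+y_2)$ decreases in
$y_1,y_2\in[0,r]$, so the last numerator is at least $2(r-r_*)^2(r+r_*)$.
Put $\tau=r/(r+r_*)$ and $Z=(r-r_*)X/\Delta$. Apart from the two brackets,
$\cQ_+/K$ is therefore at least
\[
\frac2\tau|Z|^2+2\gamma\Re(\bar RZ)
+\Big(\gamma(1+2\tau)+\frac L{r^2}-m^2\Big)|R|^2
\ge\Big(\gamma+\frac{\tau\gamma(4-\gamma)}2+L-m^2\Big)|R|^2\ge0 .
\]

For $\cQ_-$ put $\zeta=r_*^2-r^2$, $D=(\Delta/r)'$ and $Z=rX/\Delta$. Then
\begin{gather*}
\cQ_-/\alpha=\mathfrak a|Z|^2+2\mathfrak b\Re(\bar RZ)
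+\big(\mathfrak c+\zeta(L-1+3m^2r^2)\big)|R|^2,\\
\mathfrak a=4\Delta+\zeta D,\qquad
\mathfrak b=\Delta\Big(2-\frac\zeta{2r^2}\Big),\qquad
\mathfrak c=\Delta+\zeta\Big(1-\frac D2\Big).
\end{gather*}
We have $D=1-a^2-3r^2-a^2r^{-2}\le1$. The logarithmic derivative of
$\Delta_1\Delta_2/r$ gives
\[
D\ge\frac\Delta r\Big(\frac1r-\frac1{r_+-r}\Big).
\]
We show that $\mathfrak a\ge2\Delta$ and
$\mathfrak a\mathfrak c\ge\mathfrak b^2$.
\begin{itemize}
\item[--] If $D\le0$, then $r\ge r_+/2$. So $\zeta\le3r^2$ and
$\mathfrak b^2\le4\Delta^2$. Moreover
\[
v:=\zeta|D|\le\frac\Delta r(r_+^2-r^2)
\Big(\frac1{r_+-r}-\frac1{r_++r}\Big)=2\Delta .
\]
Hence $\mathfrak a\ge2\Delta$ and
$\mathfrak a\mathfrak c\ge(4\Delta-v)(\Delta+v/2)\ge4\Delta^2$.
\item[--] If $D>0$ and $\zeta\le8r^2$, then
$\mathfrak a\mathfrak c\ge4\Delta^2\ge\mathfrak b^2$.
\item[--] If $\zeta>8r^2$, then $r<r_+/3$ and $D\ge\Delta/(2r^2)$. Since
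$\Delta\le r^2$, we get
$\mathfrak a\mathfrak c\ge\zeta^2D/2\ge\zeta^2\Delta^2/(4r^4)\ge\mathfrak b^2$.
\end{itemize}
Thus $\cQ_-\ge0$. If $r_*=r_+$, then $\mathfrak c\lesssim\zeta(L-1)$, and
so $\cQ_-\gtrsim\alpha\mathfrak a|Z|^2$.
\end{proof}

\subsection{The superradiant gain}
\begin{proposition}\label{gain}
For real $\omega\ne\omega_\pm$ the solutions $e_-,e_+$ are linearly
independent, and $|A_-^{\rm out}|+|A_+^{\rm out}|\lesssim|A_-|+|A_+|$ for
every solution of \eqref{ode}. For $\omega_+<\omega<\omega_-$ the
transmission coefficient $\mathfrak t$, defined by
$\mathfrak te_+=\bar e_-+\mathfrak re_-$, satisfies
\[
|\mathfrak r|^2-1=|\mathfrak t|^2\le\frac{r_+}{r_-}\Big(\frac{\Xi n}L\Big)^2
\le\Xi^2\frac{r_+}{r_-}.
\]
\end{proposition}
\begin{proof}
If $\varsigma_-=\varsigma_+$, use \eqref{flux}; this includes $n=0$.
Otherwise $\omega=n\Omega(r_*)$ with $r_*\in(r_-,r_+)$. Then
$K=\alpha(r^2-r_*^2)$ with $\alpha=\Xi\omega$, and \eqref{Lbound} holds.
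For $R=e_\pm$ we have $X=O(\Delta)$ at $r_\pm$. Hence
\[
\cF_+(r_+)=\gamma(r_+-r_*)-V(r_+)/r_+\le-L/r_+,\qquad
\cF_-(r_-)=r_-V(r_-)\ge r_-L .
\]
By Lemma \ref{mono} we get at $r=r_*$
\[
-\Re(\bar e_+\p_xe_+)\ge\mu_+:=\frac L{2\alpha r_+},\qquad
\Re(\bar e_-\p_xe_-)\ge\mu_-:=\frac{Lr_-}{2\alpha r_*^2}.
\]
So the Wronskian $\mathcal W$ of $e_-,e_+$ satisfies
\[
|\mathcal W|=|e_-e_+|\,\Big|\frac{\p_xe_-}{e_-}-\frac{\p_xe_+}{e_+}\Big|
\ge\mu_-\Big|\frac{e_+}{e_-}\Big|+\mu_+\Big|\frac{e_-}{e_+}\Big|
\ge2\sqrt{\mu_-\mu_+}.
\]
Both transmission coefficients have modulus $2/|\mathcal W|$, and
$2\alpha r_*\le\Xi n$. The reflection coefficients are controlled by
\eqref{flux}.
\end{proof}

\subsection{Local bounds}
Put $\lambda=L+n^2$. Suppose that $L\gtrsim n^2$ and $K^2\le\Delta V/2$ on
$\tilde J_j$. Then $(|R|^2)_{xx}\gtrsim\lambda z_j^2|R|^2$ there. The
maximum principle and the equation give
\begin{equation}\label{agmon}
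\sup_{J_j}\big(|R|+z_j^{-1}|R_x|\big)\lesssim
e^{-c\sqrt\lambda}\sup_{\tilde J_j}|R| .
\end{equation}
By \eqref{barrier} and \eqref{Lbound} this applies for
$\omega\in\tilde B_j$.

\begin{proposition}\label{bounds}
Let $1\le j\le N$ and $\omega\ne\omega_\pm$. Let $R$ solve \eqref{ode} with
$|A_-|^2+|A_+|^2\le1$. Norms are taken with respect to $dx$.
\begin{enumerate}
\item[i)] If $Y\ge1$ and $|\omega-\omega_-|\le Ynz_j$, then
$z_j\|R\|_{L^2(J_j)}\le C_Yn^p\log\big(2+nz_j/|\omega-\omega_-|\big)$.
\item[ii)] If $\omega\in\tilde B_j$, then
$z_j\|R\|_{L^2(J_j)}+\|R_x\|_{L^2(J_j)}\lesssim1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Constants may depend on $Y$. Put $\sigma=\kappa+|\omega-\omega_-|/n$. In
both cases $|\omega|\lesssim n$ and $\sigma\lesssim z_j$, and in case ii)
$\sigma\simeq z_j$. It suffices to show that
\begin{equation}\label{poly}
z_j^{1/2}\sup_{\tilde J_j}|R|\lesssim\lambda^p\log(2+z_j/\sigma).
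\end{equation}
Indeed, \eqref{agmon} removes the factor $\lambda^p$ if
$\omega\in\tilde B_j$ or if $L\ge C_Yn^2$, and otherwise
$\lambda\lesssim n^2$. By Prop.~\ref{gain} all four amplitudes of $R$ are
$O(1)$. The same is true of $\Re R$ and $\Im R$, so we may assume that $R$
is real. With $d\xi=\Delta^{-1/2}dr$ and $w=\Delta^{1/4}R$ we have
$w_\xi=\Delta^{-1/4}(R_x+\Delta'R/4)$ and
\begin{equation}\label{liou}
w_{\xi\xi}+Qw=0,\qquad
Q=\frac{K^2+(\Delta')^2/16}\Delta-\frac{\Delta''}4-V .
\end{equation}

\emph{Step 1: bounds near the horizons.} Let $c$ be small. We find points
$\hat r_\pm$ with
\begin{equation}\label{data}
\begin{gathered}
\lambda^{-3}\sigma\lesssim\hat r_--r_-\le Cc\,\sigma,\qquad
\lambda^{-3}\lesssim r_+-\hat r_+\le Cc,\\
|w|+|w_\xi|+|Q|\lesssim\lambda^p\quad\text{at }\hat r_\pm,
\end{gathered}
\end{equation}
where $C$ is independent of $c$. Then
$\tilde J_j\subset[\hat r_-,\hat r_+]$. Fix a sign, and put
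$\epsilon=|K_\pm|$, $\varrho=|r-r_\pm|$, $\kappa_-=\kappa$, $\kappa_+=1$.
The function $\mathcal G=(|R_x|^2+K^2|R|^2)/|K|$ tends to
$2(|A_\pm|^2+|A_\pm^{\rm out}|^2)$ at $r_\pm$, and
$|\mathcal G'|\le(V+|K'|)\mathcal G/|K|$. Therefore
\begin{equation}\label{near}
|K|\simeq\epsilon,\qquad\mathcal G\simeq|A_\pm|^2+|A_\pm^{\rm out}|^2
\qquad\text{for }\varrho\le\varrho_0:=c\epsilon/\lambda .
\end{equation}
If $\epsilon\ge c_1\kappa_\pm\lambda^{-2}$, with $c_1$ fixed below, the
point $\varrho=\varrho_0$ satisfies \eqref{data}.

Suppose now that $\epsilon<c_1\kappa_\pm\lambda^{-2}$. Then \eqref{Lbound}
holds. At the opposite horizon $|K|\simeq n$, so $\hat r_\mp$ has already
been found, at a distance $\gtrsim\lambda^{-1}$ from $r_\mp$. Let $C_1$ be
large and $c_1$ small compared with $C_1^{-1}$. For
$\varrho_0\le\varrho\le C_1\epsilon$ we have
$\Delta\simeq\kappa_\pm\varrho$ and $|K^2-\Delta V|\lesssim\lambda\Delta$.
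Integrating \eqref{ode} from $\varrho_0$ gives
\[
|R_x|\lesssim\lambda\varrho\,(\epsilon^{-1/2}+\sup|R|),\qquad
|R'|\lesssim\lambda\kappa_\pm^{-1}(\epsilon^{-1/2}+\sup|R|),
\]
with the supremum taken over this interval. Thus
$|R|\lesssim\epsilon^{-1/2}$ and $|R_x|\lesssim\lambda\epsilon^{1/2}$
there.

We apply Lemma \ref{mono} to $K_0=K-K_\pm=\Xi\omega(r^2-r_\pm^2)$, with the
same $L$, between $\varrho=C_1\epsilon$ and $\hat r_\mp$. By the bounds
just obtained, $|\cF_\mp|\lesssim\lambda^p$ at both ends of this interval.
On it $|K_0|\simeq n\varrho$, and the source $G=(K_0^2-K^2)R$ is
$O(\epsilon|K_0R|)$. Since $R$ is real, $|X|^2=R_x^2+K_0^2R^2$. So the last
term in \eqref{current} is
\[
O\Big(\epsilon\Big(\frac{|K_0|}{\Delta^2}+\frac n{|K_0|\Delta}\Big)|X|^2\Big).
\]
Its ratio to the lower bound in Lemma \ref{mono} is
$O(\lambda^2\epsilon/\kappa_\pm+\epsilon/\varrho)=O(c_1+C_1^{-1})$. Hence
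it can be absorbed, and the integral of that lower bound is
$O(\lambda^p)$. We obtain a point with
$c\kappa_\pm/2\le\varrho\le c\kappa_\pm$ at which
$R_x^2+K_0^2R^2\lesssim\lambda^p\kappa_\pm$. This point satisfies
\eqref{data}.

\emph{Step 2: large $\lambda$.} For $\tau\ge0$, $\Delta(Q-\tau)$ is a
polynomial in $r$ which is positive at $r_\pm$. Its third derivative is
$24r(\Xi^2\omega^2+L+\tau)+O(1)$, and $\omega^2+L\gtrsim\lambda$ by
\eqref{Lbound}. So for $\lambda\ge\lambda_0$ it has at most three zeros in
$[r_-,r_+]$, counted with multiplicity, and $\{Q<\tau\}$ is an interval.
Hence $Q_+=\max(Q,0)$ first decreases and then increases. The same holds
for Sonin's function $w_\xi^2+Q_+w^2$. Indeed its derivative is $Q_\xi w^2$
where $Q>0$, and it is $2|Q|ww_\xi$ where $Q\le0$, in which region $ww_\xi$
increases. By \eqref{data} we get $|w_\xi|\lesssim\lambda^p$ on
$[\hat r_-,\hat r_+]$. On $\tilde J_j$ we have
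$\xi-\xi(\hat r_-)\lesssim\log\lambda+\log(2+z_j/\sigma)$, and
\eqref{poly} follows.

\emph{Step 3: $\lambda\le\lambda_0$.} On $[\hat r_-,\hat r_+]$ we now have
$d\xi\simeq dz/z$ and $Q=\mu+O(z+\sigma/z)$ for a constant $\mu$. So
$Q-\mu$ decays exponentially in the $\xi$-distance to the end points. By
Gronwall's lemma we may remove a piece of bounded length at each end. On
the remaining interval, if any, let $\varpi$ be the distance to its end
points. We can arrange that $\int(1+\varpi)|Q-\mu|\,d\xi\le1/2$. A solution
of $w_{\xi\xi}+\mu w=G$ with bounded Cauchy data at both ends satisfies
\[
|w|\le(1+\varpi)(C+\|G\|_{L^1}).
\]
For $\mu\ge0$ this follows by variation of constants from the nearer end.
For $\mu<0$ it follows from the maximum principle, since the Dirichlet
Green function is at most $\varpi$. Taking $G=(\mu-Q)w$ we get
$|w|\lesssim1+\varpi$, which implies \eqref{poly}.
\end{proof}

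\section{Boundedness of the evolution 1: charge space}\label{secB1}
\subsection{Wave packets}
Here $n=0$ is allowed. Let $\cD$ be the space of finite families
$A=(A_{\pm,\nu})$ of functions in
$C_0^\infty(\R\setminus\{\omega_-,\omega_+\})$. We identify $A$ with the
profile
\[
F_\pm=(2\pi)^{-1/2}\int e^{-i\omega t}|K_\pm|^{-1/2}
\sum_\nu A_{\pm,\nu}(\omega)S_\nu(\omega)\,d\omega .
\]
Then $\cD$ is dense in $\cP^s$, and
\[
|A|_s^2:=|F|_s^2=2\sum_{\pm,\nu}\int|\omega-\omega_\pm|^{2s-1}
|A_{\pm,\nu}|^2\,d\omega .
\]
We abbreviate $|A|=|A|_{1/2}$. By Prop.~\ref{gain} there is a unique
solution $R_{\omega\nu}$ of \eqref{ode} with incoming amplitudes
$A_{\pm,\nu}(\omega)$. We \emph{define} $WA$ as the Cauchy data at $t=0$ of
the solution
\[
u^A(t)=(2\pi)^{-1/2}\int e^{-i\omega t}u_\omega\,d\omega,\qquad
u_\omega=\sum_\nu R_{\omega\nu}S_\nu(\omega).
\]
Clearly $e^{-itH}WA=W(e^{-i\omega t}A)$. The formula \eqref{wave} will be
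recovered in Sects.~\ref{secAC1} and \ref{secAC2}.

\begin{lemma}\label{packets}
Let $A,\tilde A\in\cD$.
\begin{enumerate}
\item[i)] $\|e^{-itH}WA-f^F(t)\|_s=O(|t|^{-s})$ as $t\to-\infty$, for
$s=\frac12$ and $s=1$.
\item[ii)] $\|e^{-itH}WA\|_1$ tends to $|A|_1$ as $t\to-\infty$ and to
$|A^{\rm out}|_1$ as $t\to+\infty$. Moreover
\[
q(WA,W\tilde A)=2\sum_{\pm,\nu}\int\varsigma_\pm\bar A_{\pm,\nu}
\tilde A_{\pm,\nu}\,d\omega ,
\]
and the term with sign $\pm$ is the limit, as $t\to-\infty$, of the charge
cut off to a neighborhood of $x=\pm\infty$.
\item[iii)] If the indices $\nu$ and the supports stay in fixed compact
sets, the latter avoiding $\omega_\pm$, then $\|WA\|_s\le C|A|$ for
$0\le s\le1$. Here $C$ depends on these sets and on all parameters.
\end{enumerate}
\end{lemma}
\begin{proof}
Insert \eqref{jost} and integrate by parts in $\omega$. On $\pm x\ge0$ the
incoming part of $u^A$ is $O(\jap{t\pm T}^{-\infty})$, and the outgoing
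part is $O(\jap{t\mp T}^{-\infty})$, with all derivatives. Replacing
$b_\pm$ by $1$ produces errors that are smaller by a factor
$\jap x^{-1}$. So the difference $g$ in i) has $\|g\|_1=O(|t|^{-1})$ and
$\|g\|_0\lesssim\|g_0\|+\|\jap xg_1\|=O(1)$, and we interpolate. Part ii)
follows from Plancherel's formula, since $k\to\omega_\pm$ and
$\beta\to\Xi^2(r_\pm^2+a^2)^2$ at the two ends.

For iii) with $s=1$, use Plancherel's formula for the main terms and
Minkowski's inequality for the errors. Next,
$|k-\omega_\pm|\le C\sqrt\Delta$ on $\supp i_\pm$. So, as in
Lemma~\ref{local},
\[
\|i_\pm WA\|_0=\|i_\pm(H-\omega_\pm)W((\omega-\omega_\pm)^{-1}A)\|_0
\le C\|W((\omega-\omega_\pm)^{-1}A)\|_1 .
\]
Taking $i_-+i_+=1$ gives the case $s=0$, and we interpolate.
\end{proof}

By iii), $W$ and the statement ii) extend to $L^2$ amplitudes with such
supports. For $f=WA$ and a locally bounded Borel function $\phi$ we write
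$\phi(H)f=W(\phi A)$.

\subsection{The main estimate}
\begin{proposition}\label{key}
We have $\|WA\|_{1/2}\simeq|A|$ for all $A\in\cD$.
\end{proposition}
\begin{proof}
It suffices to prove the upper bound. Indeed, it gives
$|A|^2=q(WA,W(\varsigma A))\lesssim\|WA\|_{1/2}|A|$. For $n=0$ we have
$\|f\|_{1/2}^2=q(f,\sgn(H)f)=|A|^2$, so let $n\ge1$. Fix compact sets as in
Lemma~\ref{packets} iii), and let $C_*<\infty$ be the best constant in
$\|WA\|_{1/2}\le C_*|A|$ for them. We must show that $C_*\lesssim1$. For
$f=WA$ and $\tau\ge0$ put
\begin{gather*}
f_j^\pm(\tau)=e^{-\tau|H-\ell_j|}1_{\{\pm(H-\ell_j)>0\}}f,\qquad
f_j^\pm=f_j^\pm(0),\\
E_j(A)=z_j^2\sum_\pm\int_0^\infty\|(f_j^\pm(\tau))_0\|^2_{L^2(U_j)}\,d\tau .
\end{gather*}
We write $q_\Theta(f,g)=q(f,\Theta g)$ and $q_\Theta(f)=q_\Theta(f,f)$.

\emph{Step 1: the local charge controls the local norm.} Let
$g(\tau)=\chi_jf_j^\pm(\tau)$. Then
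\[
\mp\p_\tau g=(H-\ell_j)g-[H,\chi_j]f_j^\pm(\tau).
\]
Integrating $\p_\tau q(g,g)$ over $(0,\infty)$ and using Lemma~\ref{local}
ii), iii), we find
\[
c\int_0^\infty\|g\|_1^2\,d\tau\le\pm q_{\chi_j^2}(f_j^\pm)+CE_j,\qquad
\int_0^\infty\|\p_\tau g\|_0^2\,d\tau\lesssim
\int_0^\infty\|g\|_1^2\,d\tau+E_j .
\]
Also $\|g(0)\|_{1/2}^2\le2\int_0^\infty\|g\|_1\|\p_\tau g\|_0\,d\tau$. With
Lemma~\ref{local} i) this gives
\begin{equation}\label{step1}
c\|f\|_{1/2}^2\le\sum_j\big(q_{\chi_j^2}(f_j^+)-q_{\chi_j^2}(f_j^-)\big)
+C\sum_jE_j .
\end{equation}

\emph{Step 2: summing the charges.} Put $g_j=1_{B_j}(H)f$, so that
$f_{j-1}^+=f_j^++g_j$. If $N=\infty$, only finitely many $g_j$ are non
zero. Summation by parts gives
\[
\sum_jq_{\chi_j^2}(f_j^+)=q(f_N^+,f_N^+)
+\sum_{j\ge1}\big(q_{\Theta_j}(g_j)+2\Re q_{\Theta_j}(g_j,f_j^+)\big).
\]
The first term is at most $|A|^2$. For $\omega\in B_j$,
Prop.~\ref{bounds} ii) shows that
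\begin{equation}\label{source}
z_j^2\|u_\omega\|^2_{L^2(J_j)}+z_j^{-2}\|[h_0,\Theta_j]u_\omega\|^2
\lesssim\sum_{\pm,\nu}|A_{\pm,\nu}(\omega)|^2 .
\end{equation}
Let $v(t)$ be the first component of $e^{-itH}g_j$. The time derivative of
$q_{\Theta_j}(e^{-itH}g_j)$ is $i(v|[h_0,\Theta_j]v)$. We integrate it over
$(-\infty,0)$. By Lemma~\ref{packets} ii), \eqref{source} and Plancherel's
formula we get $|q_{\Theta_j}(g_j)|\lesssim|1_{B_j}A|^2$.

For the cross term put $g_j(\tau)=e^{-\tau(\ell_j-H)}g_j$. Then
\[
\p_\tau q\big(\Theta_jg_j(\tau),f_j^+(\tau)\big)
=q\big([\Theta_j,H]g_j(\tau),f_j^+(\tau)\big).
\]
The Laplace transform is bounded on $L^2(0,\infty)$. So \eqref{source}
gives $|q_{\Theta_j}(g_j,f_j^+)|\lesssim|1_{B_j}A|\,E_j^{1/2}$. The terms
$f_j^-$ are treated in the same way, using $f_j^-=f_{j-1}^-+g_j$ and the
cutoffs $1-\Theta_j$. Hence \eqref{step1} becomes
\begin{equation}\label{step2}
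\|f\|_{1/2}^2\lesssim|A|^2+\sum_jE_j(A).
\end{equation}

\emph{Step 3: the errors.} Note that $E_j^{1/2}$ is a seminorm.
Prop.~\ref{bounds} ii) and the boundedness of the Laplace transform give
$\sum_jE_j(1_{Z_j}A)\lesssim\sum_j|1_{Z_j}A|^2\lesssim|A|^2$.

For $i\in\mathbb Z$ let $A^i$ be the part of $A$ where
$2^i\le|\omega-\omega_-|<2^{i+1}$. Put $y=2^i/(nz_j)$ and
$A^{ij}=(1-1_{Z_j})A^i$. On the support of $A^{ij}$ we have
$|\omega-\ell_j|\gtrsim nz_j(1+y)$. By \eqref{hardy},
$nz_j\|g_0\|^2_{L^2(U_j)}\lesssim\|g\|^2_{1/2}$ for any $g$. So the
definition of $C_*$ gives
\begin{equation}\label{soft}
E_j(A^{ij})^{1/2}\lesssim C_*\,n^{-1}(1+y)^{-1/2}|A^i| .
\end{equation}
On the other hand, Prop.~\ref{bounds} i) and the Cauchy-Schwarz inequality
in $\omega$ give
\begin{equation}\label{hard}
E_j(A^{ij})^{1/2}\le C_Yn^py^{1/2}\log(2+y^{-1})|A^i|
\le C_Y'n^py^{1/4}|A^i|\qquad\text{if }y\le Y.
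\end{equation}
If one of $i,j$ is fixed, $y$ runs through a geometric progression. We
apply Schur's test, with \eqref{hard} for $y\le y_0$ and \eqref{soft} for
$y>y_0$. Choosing $y_0=n^{-4p}$, resp.\ $y_0=Y$, we obtain from
\eqref{step2}
\[
C_*\le C+CC_*\,n^{-1}\log(2n),\qquad\text{resp.}\qquad
C_*\le C_Yn^p+CC_*Y^{-1/2}.
\]
The first inequality bounds $C_*$ for $n\ge n_1$, with $n_1$ large. The
second, with $Y$ large, bounds it for $n\le n_1$.
\end{proof}

Thus $W$ extends to an isomorphism of $\cP^{1/2}$ onto a closed invariant
subspace of $\cE^{1/2}$, on which $e^{-itH}$ is uniformly bounded.

\section{Asymptotic completeness 1: charge space}\label{secAC1}
\subsection{Solutions without radiation}
\begin{lemma}\label{unique}
Let $n\ge0$ be admissible, $s\in\{0,\frac12\}$ and $g\in\cE^s$. If
$\|e^{-itH}g\|_s$ is polynomially bounded and $q(g,WA)=0$ for all
$A\in\cD$, then $g=0$.
\end{lemma}
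\begin{proof}
Let $v$ be the first component of $g(t)=e^{-itH}g$. Take
$\psi\in C_0^\infty(\R_x)$, $\phi\in C_0^\infty(\R\setminus\{\omega_\pm\})$
and an index $\nu$. By Prop.~\ref{gain} we can solve
$-R_{xx}-(K^2-\Delta V)R=\psi$ with $R$ a multiple of $e_\pm$ near
$\pm\infty$. We can also solve it with $R$ a multiple of $\bar e_\pm$
there. Integrating these two solutions against
$e^{-i\omega t}\phi(\omega)S_\nu(\omega)$ gives two solutions of
\[
P(i\p_t)u=G:=\psi(x)\int e^{-i\omega t}\phi(\omega)S_\nu(\omega)\,d\omega .
\]
Let $f^{\rm ret}(t),f^{\rm adv}(t)$ be their Cauchy data. As in
Lemma~\ref{packets}, $f^{\rm ret}$ decays rapidly as $t\to-\infty$ and
$f^{\rm adv}$ decays rapidly as $t\to+\infty$. Their difference is of the
form $e^{-itH}WA$. Integrating $\frac d{dt}q(g(t),f^{\rm ret}(t))$ over
$\R$, we get
\[
i\int\bar vG\,dt\,dx\,dS=\lim_{t\to+\infty}q(g(t),f^{\rm ret}(t))=q(g,WA)=0 .
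\]
The gaps $L_{\nu+1}-L_\nu$ tend to infinity by the Sturm-Liouville
asymptotics, and $\cA(\omega)-\cA(0)$ is bounded. So the
$\omega$-derivatives of the eigenprojections are bounded in $\nu$, and the
expansion of a smooth function on $S^2$ in the $S_\nu(\omega)$ converges in
$L^2$ with all its $\omega$-derivatives. Hence the time Fourier transform
of $v$, and with it that of $g(t)$, is supported in
$\{\omega_-,\omega_+\}$. Thus $g(t)$ is an exponential polynomial. If
$g\ne0$, then $H$ has an eigenvector $\tilde g\in\cE^s$ with eigenvalue
$\omega=\omega_\pm$.

For $n=0$ this is impossible. For $n\ge1$ let $\chi$ be a cutoff to a
neighborhood of the end $\mp$, on which $\omega-k$ stays away from zero.
Then $\chi\tilde g_0\in\cH$. For $s=0$ this is clear. For $s=\frac12$ it
holds because $\chi\tilde g_0=\chi(\omega-k)^{-1}\tilde g_1$ lies in both
$h_0^{-1/4}\cH$ and $h_0^{1/4}\cH$. But no non zero combination of
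$e_\mp,\bar e_\mp$ is square integrable at that end. So all separated
components of $\tilde g_0$ vanish, which is a contradiction.
\end{proof}

\subsection{Absence of growing solutions}
For $\kappa>0$, a \emph{quasinormal mode} is a solution $e^{-i\omega t}u$
that extends smoothly across both future horizons. We use the following
results.
\begin{itemize}
\item[--] \cite[Thms.~1.5, 2.1]{PV}: quasinormal modes are real analytic.
They form the kernels of a family of Fredholm operators of index zero,
analytic in $\omega$ near $\{\Im\omega\ge0\}$ and invertible for large
$\Im\omega$. The mass enters this family as a bounded additive term.
\item[--] \cite[Thm.~1.6]{PV}: the forward solution for a source in
$C_0^\infty$ is a finite sum of generalized quasinormal modes, plus a
remainder which decays exponentially in all Sobolev norms, up to and across
the horizons.
\item[--] \cite[Thm.~1.1]{Hi}: for $m=0$ there is no quasinormal mode with
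$\Im\omega>0$.
\end{itemize}

\begin{lemma}\label{temp}
If $\kappa>0$ and $f\in C_0^\infty$, then $\|e^{-itH}f\|_{1/2}$ is
polynomially bounded.
\end{lemma}
\begin{proof}
We use the standard continuity argument, cf.\ \cite{DRS1,Hi}. Our $n$ is
admissible for every mass in $[0,m]$. For these masses there is no
quasinormal mode with real $\omega$ and angular momentum $n$. Indeed, for
$\omega\ne\omega_\pm$ its radial parts vanish by Prop.~\ref{gain}. For
$\omega=\omega_\pm$ they satisfy $\Im(\bar RR_x)=0$ at $r_\pm$, so their
amplitude at the other horizon is zero.

A mode with $\Im\omega>0$ decays exponentially in $x$, so
$(u|h_0u)=(u|(\omega-k)^2u)$. Taking imaginary and real parts gives
$|\omega|\le\sup|k|$. By Rouch\'e's theorem for analytic Fredholm families,
the number of these modes is the same for all masses in $[0,m]$. Hence it
is zero. By the expansion theorem the solution and its derivatives are
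bounded for $t\ge0$, and they are supported in $|x|\le C\jap t$. We
conclude by \eqref{hardy}. Negative times follow by reflection.
\end{proof}

\subsection{Proof of Thm.~\ref{main} (1)}
Suppose first that $\kappa>0$, and let $f\in C_0^\infty$. By
Prop.~\ref{key} and Lemma~\ref{packets} ii) there is $A\in\cP^{1/2}$ such
that $f-WA$ is $q$-orthogonal to $W\cD$. Lemmas \ref{temp} and \ref{unique}
give $f=WA$. So $W$ is onto, and
$\|e^{-itH}\|_{\mathcal B(\cE^{1/2})}\lesssim1$ uniformly in $\kappa$.

If $\kappa=0$, increasing $M$ slightly gives subextremal parameters. We use
$x$ as a common coordinate. Fix $t$ and $f,g\in C_0^\infty$. By finite
propagation speed, $q(g,e^{-itH}f)$ is continuous in $M$. Let $\chi$ be a
compactly supported cutoff, equal to $1$ on the supports of $f$ and $g$,
with $|\chi_x|\lesssim\jap x^{-1}$. Once $M$ is close enough to its limit,
\eqref{hardy} shows that $\chi$ maps the limiting spaces $\cH$ and
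$h_0^{-1/2}\cH$ to the perturbed ones, and back, with norm $O(1)$. By
duality and interpolation the two charge norms of $f$, and those of $g$,
are then comparable. In the limit we obtain
$|q(g,e^{-itH}f)|\lesssim\|f\|_{1/2}\|g\|_{1/2}$. So the group is uniformly
bounded also for $\kappa=0$. For $n=0$ it is unitary. In both cases $W$ is
onto by Lemma~\ref{unique}. Finally, \eqref{wave} holds in $\cE^{1/2}$ by
Lemma~\ref{packets} i).\qed

\section{Boundedness of the evolution 2: energy space}\label{secB2}
\subsection{The upper bound}
The quantity $q(f,Hf)=\|f\|_1^2+q(f,kf)$ is conserved, and
$|q(f,kf)|\lesssim n\|f\|_{1/2}^2$. So by Thm.~\ref{main} (1) the group is
uniformly bounded for the norm
\[
\|f\|_\cap^2=\|f\|_1^2+n\|f\|_{1/2}^2 .
\]
By Sz.-Nagy's theorem it is unitary for a uniformly equivalent norm. Thus
$H$ has a Borel functional calculus which is bounded for $\|\cdot\|_\cap$.
If $A$ is supported in $|\omega|\lesssim n$, then
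$\|WA\|_\cap^2\lesssim n|A|^2$. Moreover, \eqref{hardy} and interpolation
give
\begin{equation}\label{middle}
\|f\|_\cap^2\lesssim z_j^{-1}\|f\|_1^2\qquad
\text{if }\sqrt\Delta\gtrsim z_j\text{ on }\supp f .
\end{equation}

\begin{lemma}\label{ends}
If $j=0$, or if $j=N<\infty$, then
$\|e^{-itH}\chi_j^2f\|_1^2\lesssim z_j^{-1}\|f\|_1^2$ for all $t$.
\end{lemma}
\begin{proof}
We drop the index from $\chi_j,\ell_j,Z_j,U_j,\cO_j$. Let $H_D$ be the
operator $H$ on the half cylinder $\cO$, with a Dirichlet condition at its
boundary. By Lemma~\ref{local} ii), $H_D$ is selfadjoint on its energy
space for the scalar product $q(\cdot,(H-\ell)\,\cdot)$, and $\ell$ is not
an eigenvalue. The radial solution vanishing at the boundary is real up to
a factor, so it is never a multiple of a Jost solution. We use it to define
wave packets $W_DA$, with one amplitude $A_\nu$ for each $\nu$, supported
away from $\ell$. The proofs of Lemmas \ref{packets} and \ref{unique} show
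that $\|W_DA\|_1\simeq|A|_1$ and that these wave packets are dense. We
approximate $\chi f$ by them. It then suffices to prove
\[
\|e^{-itH}\chi W_DA\|_1^2\lesssim z_j^{-1}|A|_1^2 .
\]

If $A$ is supported in $|\omega-\ell|\ge c_0nz_j/4$, Lemma~\ref{local}
gives
\[
\|\chi W_DA\|_0\lesssim\|W_D((\omega-\ell)^{-1}A)\|_1
\lesssim(nz_j)^{-1}|A|_1 .
\]
Hence $\|\chi W_DA\|_\cap^2\lesssim z_j^{-1}|A|_1^2$, as required.

So let $A$ be supported in $|\omega-\ell|\le c_0nz_j/2$. On $\cO$ we have
$|(K^2)'|+\Delta|V'|\le C\delta|\Delta'|V$, with $C$ independent of
$\delta$. So $K^2-\Delta V$ decreases from the horizon to the boundary, if
$\delta$ is small. For a real solution $R$ vanishing at the boundary,
$R_x^2+(K^2-\Delta V)_+R^2$ then decreases as well, as in Step~2 of
Prop.~\ref{bounds}. Thus
$|R_x|^2\lesssim|\omega-\ell||A_\nu(\omega)|^2$ on $\cO$. Integrating from
the boundary and using \eqref{agmon}, we get
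\[
|R_x|+z_j|R|\lesssim n^{-1}|\omega-\ell|^{1/2}|A_\nu(\omega)|
\qquad\text{on }U.
\]
Let $g(t)=e^{-itH_D}W_DA$ and
$G(t)=[H,\chi]g(t)=\int e^{-i\omega t}G_\omega\,d\omega$. Then $G$ is
supported in $U$, its first component vanishes, and
\begin{equation}\label{Gest}
\int\|G_\omega\|_1^2\,d\omega\lesssim z_jn^{-2}|A|_1^2 .
\end{equation}
By Duhamel's formula,
\[
e^{-itH}\chi g(0)=\chi g(t)-ie^{-itH}I,\qquad
I=\int_0^te^{it'H}G(t')\,dt' .
\]
Here $\|\chi g(t)\|_1\lesssim|A|_1$. Let $\Pi=1_Z(H)$. On the range of
$1-\Pi$ we integrate in $t'$ first, which produces the factor
$(H-\omega)^{-1}=O((nz_j)^{-1})$. By \eqref{middle} and \eqref{Gest},
\[
\|(1-\Pi)I\|_\cap\lesssim(nz_j)^{-1}\int\|G_\omega\|_\cap\,d\omega
\lesssim z_j^{-1/2}|A|_1 .
\]
For $\tilde A$ supported in $Z$, Prop.~\ref{bounds} ii), \eqref{Gest} and
Plancherel's formula give
\[
|q(W\tilde A,I)|\lesssim\int\|u^{\tilde A}(t')\|_{L^2(U)}\|G(t')\|_1\,dt'
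\lesssim z_j^{-1/2}n^{-1}|\tilde A|\,|A|_1 .
\]
Hence $\|\Pi I\|_\cap^2\lesssim n\|\Pi I\|_{1/2}^2\lesssim z_j^{-1}|A|_1^2$.
\end{proof}

We now prove the upper bound in Thm.~\ref{main} (2); for $n=0$ the group is
unitary. Given $t$, let $j\ge1$ be the first index with $z_j\le c/\jap t$,
where $c$ is small. If there is no such index $j\le N$, take $j=N$. Then
$z_j^{-1}\lesssim\min(\jap t,\kappa^{-1})$. Write
\[
f=\chi_0^2f+(\Theta_j-\Theta_1)f+(1-\Theta_j)f .
\]
The first term is controlled by Lemma~\ref{ends} and the second by
\eqref{middle}. If $j=N$, the third term is $\chi_N^2f$ and
Lemma~\ref{ends} applies. Otherwise, by finite propagation speed, the
evolution of the third term stays up to time $t$ in a region where
$\sqrt\Delta\lesssim z_j$. Its energy is then $O(\|f\|_1^2)$ by
\eqref{gron}.

\subsection{The lower bound}
If $\min(\jap t,\kappa^{-1})$ is bounded, the lower bound follows from the
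upper bound for $e^{itH}$. So let $t$ be large and $\kappa$ small. For
$\omega=\omega_-$ we have $K=\Xi\omega_-z(r+r_-)$ and
$n-a\omega_-=\omega_-r_-^2/a$. Since $\Delta_2\le\Delta_2(0)=a^2/(\ri r_-)$,
\begin{equation}\label{allowed}
\frac{\Xi^2(n-a\omega_-)^2\Delta}{K^2}
=\frac{r_-^4(z+\kappa)\Delta_2}{a^2z(r+r_-)^2}
\le\frac{r_-}{4\ri}\Big(1+\frac\kappa z\Big).
\end{equation}
For $z\ge2\kappa$ the right hand side is at most $1/2$.

Consider an outgoing equatorial null geodesic with covector
$-\Omega_-dt+d\varphi+\xi\,dx$, and evaluate $K$ and $k$ at $n=1$,
$\omega=\Omega_-$. For $z\ge2\kappa$ we have
\begin{gather*}
\xi^2=K^2-\Xi^2(1-a\omega)^2\Delta\simeq z^2,\\
\beta(\omega-k)=\Xi(r^2+a^2)K+\Xi^2a(1-a\omega)\Delta\simeq z .
\end{gather*}
Hence $dx/dt=\xi/(\beta(\omega-k))\simeq1$. If the geodesic starts at time
$0$ from $z=\max(2\kappa,C/t)$ with $C$ large, it lies in $x\ge0$ at time
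$t$. Its energy $\omega-k$ with respect to the timelike vector field
$\p_t+(k/n)\p_\varphi$ has then grown by a factor
$\gtrsim\min(t,\kappa^{-1})$.

The energy of a function with respect to this vector field is a constant
multiple of $\|f\|_1^2$. We use Sbierski's results on Gaussian beams
\cite{Sb}. They give functions $u_h=b\,e^{i\psi/h}$, supported near the
geodesic, with $d\psi$ equal to its covector along it and with the
following properties as $h\to0$. The $L^2$ norms of $u_h$ and $\Box_gu_h$
over $[0,t]$ are negligible compared with the initial energy norm. The
ratio of the energies of $u_h$ at times $t$ and $0$ tends to the
corresponding ratio for the geodesic. Since $\p_\varphi\psi\ne0$ on the
geodesic, the finitely many non admissible angular momenta contribute a
negligible part of $u_h$. By Duhamel's formula and \eqref{gron}, exact
solutions of the Klein-Gordon equation achieve the same ratio in the limit.
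This completes the proof of Thm.~\ref{main} (2).\qed

\section{Asymptotic completeness 2: energy space}\label{secAC2}
By Lemma~\ref{packets} i) and Thm.~\ref{main} (2) we have
$\|e^{itH}f^F(t)-WF\|_1=O(|t|^{-1/2})$. So \eqref{wave} holds in $\cE^1$,
also for $\kappa=0$.

\subsection{Proof of Thm.~\ref{main} (3)}
Lemma~\ref{packets} ii) and the bound
$\|e^{-itH}\|_{\mathcal B(\cE^1)}\lesssim\kappa^{-1/2}$ give
\[
\kappa^{1/2}|A|_1\lesssim\|WA\|_1\lesssim\kappa^{-1/2}|A|_1 .
\]
By duality the group is bounded on $\cE^0$. So Lemma~\ref{unique} with
$s=0$ shows that $W\cD$ is dense in $\cE^1$, and $W$ is onto.

The comparison equations of \cite{GGH} are
$(i\p_t-\omega_\pm)^2u=-\p_T^2u$, for an unknown multiplied by a smooth
positive function of $(r,\theta)$ which is constant on each horizon. Their
solutions are sums of waves moving to the left and to the right, and those
with profiles in $\cD$ are dense. After multiplication by $i_\pm$, a wave
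moving in the wrong direction tends to zero as $t\to-\infty$. Up to a
constant factor, the other one is asymptotic to $f^F(t)$, because
$\Psi-\Omega_\pm T$ converges. So the direct wave operators of \cite{GGH}
exist on a dense subspace, and they are bounded because $W$ is.

By Lemma~\ref{packets} i) the inverse wave operators exist on the dense
subspace $W\cD$. Since $|k-\omega_\pm|\lesssim n\sqrt\Delta$ on
$\supp i_\pm$, the map $i_\pm$ is bounded from $\cE^1$ to the energy space
of the comparison equation, uniformly in $n$. As $e^{-itH}$ is uniformly
bounded, the limits exist on all of $\cE^1$.\qed

\subsection{Proof of Thm.~\ref{main} (4)}
Let $\kappa=0$, and let $L$ be the lowest eigenvalue of $\cA(\omega)$. Test
functions concentrated at the equator show that
$L\le(1+o(1))\Xi^2(n-a\omega_-)^2$ at $\omega=\omega_-$, as $n\to\infty$.
Fix a large $n$ and let $\omega$ decrease to $\omega_-$. From now on
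constants may depend on $n$.

Since $K$ increases with $\omega$, \eqref{allowed} gives $Q\ge1$ on
$(r_-,r_+)$, with $Q$ as in \eqref{liou}. By Step~2 of Prop.~\ref{bounds},
$Q$ first decreases and then increases. It is bounded at the points
$\hat r_\pm$ given by $|\hat r_\pm-r_\pm|=c|K_\pm|/\lambda$. So $\log Q$
has bounded variation between these points, uniformly in $\omega$. For any
solution of \eqref{liou},
\[
\big|\p_\xi\log(|w_\xi|^2+Q|w|^2)\big|\le|\p_\xi\log Q| .
\]
At $\hat r_\pm$ the quantity $|w_\xi|^2+Q|w|^2$ is comparable to
$\mathcal G$. We apply this to $R=\mathfrak te_+=\bar e_-+\mathfrak re_-$
and use \eqref{near}. We get
$|\mathfrak t|^2\simeq1+|\mathfrak r|^2\ge1$, uniformly as
$\omega\downarrow\omega_-$.

Take $A\in\cD$ with $|A|=1$ and $A_+=0$, such that $A_-$ involves only the
lowest eigenvalue and is supported in
$(\omega_-+\epsilon,\omega_-+2\epsilon)$. Then $|A|_1^2\le2\epsilon$,
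whereas $|A^{\rm out}|_1\gtrsim1$. By Lemma~\ref{packets} ii),
\[
\lim_{t\to+\infty}\frac{\|W(e^{-i\omega t}A)\|_1}{|e^{-i\omega t}A|_1}
=\frac{\lim_{t\to+\infty}\|e^{-itH}WA\|_1}{\lim_{t\to-\infty}\|e^{-itH}WA\|_1}
\gtrsim\epsilon^{-1/2}.
\]
Letting $\epsilon\to0$, we see that $W$ is unbounded from $\cP^1$ to
$\cE^1$ and that the group is not uniformly bounded on $\cE^1$. The
Banach-Steinhaus theorem gives the last assertion.\qed

\begin{thebibliography}{GGH1}
\bibitem[AAG]{AAG} Y. Angelopoulos, S. Aretakis, D. Gajic, \emph{A
non-degenerate scattering theory for the wave equation on extremal
Reissner-Nordstr\"om}, Comm. Math. Phys. 380 (2020).
\bibitem[Ba]{Ba} A. Bachelot, \emph{Superradiance and scattering of the
charged Klein-Gordon field by a step-like electrostatic potential},
J. Math. Pures Appl. 83 (2004).
\bibitem[Be]{Be} N. Besset, \emph{Scattering theory for the charged
Klein-Gordon equation in the exterior De Sitter-Reissner-Nordstr\"om
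spacetime}, arXiv:1911.12869.
\bibitem[CT]{CT} M. Casals, R. Teixeira da Costa, \emph{Hidden spectral
symmetries and mode stability of subextremal Kerr(-dS) black holes},
arXiv:2105.13329.
\bibitem[DRS1]{DRS1} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman,
\emph{Decay for solutions of the wave equation on Kerr exterior spacetimes
III: the full subextremal case $|a|<M$}, Ann. of Math. 183 (2016).
\bibitem[DRS2]{DRS2} M. Dafermos, I. Rodnianski, Y. Shlapentokh-Rothman,
\emph{A scattering theory for the wave equation on Kerr black hole
exteriors}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).
\bibitem[Dy]{Dy} S. Dyatlov, \emph{Quasi-normal modes and exponential
energy decay for the Kerr-de Sitter black hole}, Comm. Math. Phys. 306
(2011).
\bibitem[Ga1]{Ga1} D. Gajic, \emph{Azimuthal instabilities on extremal
Kerr}, arXiv:2302.06636.
\bibitem[Ga2]{Ga2} D. Gajic, \emph{Charged scalar fields on
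Reissner-Nordstr\"om spacetimes I: integrated energy estimates},
arXiv:2603.28874.
\bibitem[GGH]{GGH} V. Georgescu, C. G\'erard, D. H\"afner, \emph{Asymptotic
completeness for superradiant Klein-Gordon equations and applications to
the De Sitter Kerr metric}, J. Eur. Math. Soc. 19 (2017), arXiv:1405.5304.
\bibitem[GGH1]{GGH1} V. Georgescu, C. G\'erard, D. H\"afner, \emph{Boundary
values of resolvents of selfadjoint operators in Krein spaces}, J. Funct.
Anal. 265 (2013).
\bibitem[Ha]{Ha} D. H\"afner, \emph{Sur la th\'eorie de la diffusion pour
l'\'equation de Klein-Gordon dans la m\'etrique de Kerr}, Dissertationes
Math. 421 (2003).
\bibitem[Hi]{Hi} P. Hintz, \emph{Mode stability for the Klein-Gordon
equation on subextremal Kerr-de Sitter spacetimes}, arXiv:2608.25868.
\bibitem[Ma]{Ma} G. Mavrogiannis, \emph{Boundedness and Morawetz estimates
on subextremal Kerr de Sitter}, arXiv:2503.22077.
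\bibitem[Ol]{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions},
Academic Press, 1974.
\bibitem[PV]{PV} O. Petersen, A. Vasy, \emph{Wave equations in the Kerr-de
Sitter spacetime: the full subextremal range}, arXiv:2112.01355.
\bibitem[Sb]{Sb} J. Sbierski, \emph{Characterisation of the energy of
Gaussian beams on Lorentzian manifolds: with applications to black hole
spacetimes}, Anal. PDE 8 (2015).
\bibitem[St]{St} A. A. Starobinsky, \emph{Amplification of waves during
reflection from a rotating ``black hole''}, Sov. Phys. JETP 37 (1973).
\bibitem[TC]{TC} R. Teixeira da Costa, \emph{Mode stability for the
Teukolsky equation on extremal and subextremal Kerr spacetimes}, Comm.
Math. Phys. 378 (2020).
\bibitem[Va]{Va} A. Vasy, \emph{Microlocal analysis of asymptotically
hyperbolic and Kerr-de Sitter spaces}, with an appendix by S. Dyatlov,
Invent. Math. 194 (2013).
\end{thebibliography}

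\end{document}
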